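\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\oo}{\mathfrak o}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\Kb}{\overline K}
\newcommand{\ve}{\varepsilon}
\newcommand{\lt}{\langle\tau\rangle}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{The Hasse principle for cubic forms in nine variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cubic form in nine variables over a number field has a nontrivial zero if it has one over every completion. Nothing is assumed about its singularities. Consequently, the Artin--Davenport conjecture on cubic forms in ten variables holds over every number field. The proof combines invariant theory, a stratified geometric sieve, and cancellation in the sum over moduli in the circle method.
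\end{abstract}

\maketitle

\section{Introduction}

The Artin--Davenport conjecture asserts that a rational cubic form in $n\ge10$ variables has a nontrivial rational zero. Davenport \cite{Dav} treated $n\ge16$ and Heath-Brown \cite{HB14} treated $n\ge14$, and the conjecture has recently been proved by Bonolis, Browning, Glas and Wang \cite{BBGW}. Over a general number field the best bound has remained that of Pleasants \cite{Ple}, who needs $n\ge16$. Bernert and Hochfilzer \cite{BH} reach $n\ge14$ over imaginary quadratic fields.

In nine variables there can be local obstructions. Our main result says that there are no others, over any number field.

\begin{thm}\label{t:9}
Let $K$ be a number field and let $F\in K[x_1,\dots,x_9]$ be a cubic form. If $F$ has a nontrivial zero over every completion of $K$, then it has a nontrivial zero over $K$.
\end{thm}

Taking a suitable hyperplane section, we deduce the following.

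\begin{thm}\label{t:10}
Every cubic form in at least ten variables over a number field $K$ has a nontrivial zero over $K$.
\end{thm}

The number ten is optimal for every $K$, as the reduced norm of a central division algebra of degree three shows. The case $K=\QQ$ of Theorem~\ref{t:10} is the main theorem of \cite{BBGW}. For nonsingular forms, Theorem~\ref{t:10} is due to Heath-Brown \cite{HB10} over $\QQ$ and to Browning and Vishe \cite{BV} in general. Theorem~\ref{t:9} was proved by Hooley \cite{Hoo9,Hoo4} when $K=\QQ$ and the hypersurface is smooth or has only isolated ordinary double points. As far as we know, it is new both for arbitrary forms over $\QQ$ and for nonsingular forms over a general number field.

\subsection*{Overview of the paper}

We follow the plan of \cite{BBGW}. We suppose that $F$ is \emph{anisotropic}, meaning that it has no nontrivial zero over $K$, draw geometric conclusions, and use them to reach a contradiction by the circle method. From that paper we take the use of semistability, the stratification of exponential sums by singular support, the idea of a stratified geometric sieve, and the idea of bounding sums to a cubefull modulus by functions of smaller period.

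Let $A_q(v)$ be the relevant complete exponential sum, normalised to have typical size $1$. Roughly speaking, we must show that
\begin{equation}\label{e:goal}
\sum_{|q|\sim R}\ \sum_{0<|v|\le R^{1/3}}A_q(v)=o(R^4).
\end{equation}
There are about $R^4$ terms, so in nine variables there is no room to spare. Three new ingredients are needed.

The first is geometric. In \S\ref{s:geom} we show that the extreme cases of the dimension bounds in \cite{BBGW} occur only for forms of the $3\times3$ determinant, which satisfy the Hasse principle. In \S\ref{s:strata} we show that the rational points of the $j$th stratum lie in codimension at least $3(j+1)/2$ for every $j\ge1$. This removes the need for dimension growth estimates.

The second, in \S\S\ref{s:point}--\ref{s:mixed}, is a treatment of mixed moduli which loses only $R^\ve$ in \eqref{e:goal}, and which saves a power of the part of $q$ at which $v$ is exceptional.

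The third, in \S\ref{s:circle}, supplies the final saving. Most moduli have a factor of intermediate size, and the sum over that factor cancels on average over $v$. The other moduli have small density. Hooley obtains his saving differently, by showing that $|A_p(v)|$ has mean less than $1$. Extracting a small factor in this way is familiar from the study of multiplicative functions, as in \cite{Kat,MR}. Cancellation over $q$ on average over $v$ has been studied conditionally by Wang \cite{Wan}.

\subsection*{Final remarks}

A conjecture of Colliot-Th\'el\`ene, recalled in \cite[\S1]{BBGW}, predicts the Hasse principle for nonsingular cubic forms in five or more variables. We prove nothing for $n\le8$. Already for $n=8$ our method would need a power saving in the sum over prime moduli. Since anisotropy is used throughout, we also obtain no asymptotic formula for the number of zeros.

\section{Technical lemmas}\label{s:tech}

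\subsection{$S$-integers and boxes}

Let $S$ be a finite set of places of $K$ containing the infinite places, the ramified primes and the primes above $6$. We take $S$ large enough that the ring $\oo$ of $S$-integers is a principal ideal domain containing the coefficients of $F$, and we enlarge it finitely many times below. Implied constants may depend on $K,F,S$, on fixed weight functions, and on $\ve$ and $N$ where these appear. The value of $\ve>0$ may change from line to line, and $x\sim R$ means $R<x\le2R$.

Put $K_S=\prod_{\sigma\in S}K_\sigma$ and $|x|=\prod_{\sigma\in S}|x|_\sigma$, with normalised absolute values, so that $|q|=\#(\oo/q)$ for $0\ne q\in\oo$. Moduli and primes are nonzero elements of $\oo$ taken up to units. For a vector $v$, let $|v|_\sigma$ be the maximum norm and let $\|v\|=\prod_{\sigma\in S}|v|_\sigma$. Let $\psi$ be the standard character of $K_S$. The lattice $\oo$ is its own dual with respect to $\psi$, and we give it covolume $1$.

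For $R>0$, let $[R]\in K_S^\times$ have components $R^{1/[K:\QQ]}$ at the infinite places and $1$ elsewhere. By the unit theorem there is a compact set $\mathcal C\subset K_S^\times$ such that
\begin{equation}\label{e:unit}
\text{every $\lambda\in K_S^\times$ with $|\lambda|\sim R$ has a unit multiple in $[R]\,\mathcal C$.}
\end{equation}
A \emph{box of size $L$} is a set $\{v\in K_S^9:|v-v_0|_\sigma\le|\lambda|_\sigma\text{ for all }\sigma\in S\}$ with $|\lambda|=L$. By \eqref{e:unit}, if $v\in\oo^9$ lies in such a box and in a given class modulo $m$, then each coordinate has $O(1+L/|m|)$ possible values. A box centred at the origin contains $O(L^9)$ nonzero points of $\oo^9$. If $L'\ll L$, then subdividing at one infinite place covers a box of size $L$ by $O((L/L')^9)$ boxes of size $L'$, and any line meets $O(L/L')$ of them.

\subsection{A geometric sieve}

The following form of the Ekedahl sieve is modelled on \cite[Lemma~2.8]{BBGW}.

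\begin{lemma}\label{l:sieve}
Let $Y\subset\A^9$ be a fixed closed cone over $K$ of dimension at most $\delta\le8$, and let $S$ be large enough. Let $\mathcal V\subset\oo^9$ lie in a box of size $L$ and in one class modulo $m$. Put $T=\max(1,L/|m|)$.
\begin{enumerate}
\item We have $\#(\mathcal V\cap Y)\ll_Y T^\delta$.
\item Suppose that $\|v\|\le V$ on $\mathcal V$, where $V\ge2$. Then there are $O_Y(V^\ve T^{\delta+1})$ vectors in $\mathcal V$ which lie on $Y$ modulo some prime $p\nmid m$ with $|p|>T$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Noether normalisation, after a change of variables in $\mathrm{GL}_9(\oo)$ the ideal of $Y$ contains forms $f_i(v_1,\dots,v_\delta,v_i)$ monic in $v_i$, for $\delta<i\le9$. They have $O(T^\delta)$ common zeros in $\mathcal V$, which gives (1). For (2) we may therefore suppose that some $f_i(v)\ne0$. There are $O(T^{\delta+1})$ choices for $v_1,\dots,v_\delta,v_i$, and then $O(V^\ve)$ choices for $p\mid f_i(v)$. Each other coordinate lies in $O(1)$ classes modulo $pm$, and so has $O(1)$ values.
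\end{proof}

\subsection{Gauss sums}

\begin{lemma}\label{l:gauss}
Let $p$ be a prime and let $f\in\oo[z_1,\dots,z_9]$. Suppose that $f\bmod p$ has degree at most $2$, with quadratic part of rank $\rho$. Then for $t\ge0$,
\[
\Bigl|\sum_{z\bmod p^t}\psi(f(z)/p^t)\Bigr|\le|p|^{t(9-\rho/2)}.
\]
\end{lemma}

\begin{proof}
Fix $9-\rho$ variables so that the quadratic part is nondegenerate modulo $p$ in the others, and square the remaining sum. If $h=p^ih'$ with $i<t$ and $p\nmid h'$, then $p^{-i}(f(z+h)-f(z))$ reduces modulo $p$ to a nonconstant affine function of $z$. It is therefore equidistributed modulo $p^{t-i}$. So only the difference $h=0$ contributes, and the square equals $|p|^{t\rho}$.
\end{proof}

\section{Geometry of anisotropic cubic forms}\label{s:geom}

In this section $F$ is an anisotropic cubic form in $n\ge2$ variables over $K$. Let $X\subset\A^n$ be the cone $F=0$, and let $\Sing X$ be the cone $\nabla F=0$. Dimensions of cones are affine dimensions. Let $H(x)$ be the Hessian matrix, and let $\Phi(x,y,z)=y^tH(x)z$, a symmetric trilinear form. The first lemma goes back to Davenport \cite{Dav}; see also \cite[Lemma~3.1]{BBGW}.

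\begin{lemma}\label{l:dav}
Let $Y\subset\A^n$ be an irreducible variety over $\Kb$, and let $x$ be a smooth point of $Y$ at which $\rank H$ is maximal on $Y$. Put $T=T_xY$ and $L=\ker H(x)$. Then $\Phi(T,L,L)=0$. Moreover, the Zariski closure of $\{x\in K^n:\rank H(x)=\rho\}$ has dimension at most $\rho$.
\end{lemma}

\begin{proof}
Near $x$ the kernels of $H$ form a vector bundle on $Y$. Extend $z\in L$ to a local section $z(w)$, differentiate $H(w)z(w)=0$ along $T$, and pair with $L$. This gives the first claim. For the second, let $Y$ be a component of the closure. We may take $x$ to be a $K$-point of rank $\rho$. Then $T\cap L$ is defined over $K$ and $F$ vanishes on it. Hence $T\cap L=0$ and $\dim Y\le\rho$.
\end{proof}

In particular $\det H$ is not the zero polynomial. Also $H(x)\ne0$ for all nonzero $x\in\Kb^n$, so $F$ cannot be written in fewer than $n$ variables over $\Kb$.

\begin{lemma}\label{l:weights}
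Let $\Kb^n=\bigoplus_{i\in\mathbb Z}W_i$, with $\Phi(W_i,W_j,W_k)=0$ whenever $i+j+k<0$. Then $\sum_ii\dim W_i\ge0$. If equality holds, then the $W_i$ can be chosen again, without changing any of the spaces $W_{\le i}=\bigoplus_{j\le i}W_j$, so that $\Phi(W_i,W_j,W_k)=0$ whenever $i+j+k\ne0$.
\end{lemma}

\begin{proof}
The $\mathrm{SL}_n(\Kb)$-orbit of $F$ is closed. Otherwise, by Kempf \cite[Theorem~4.2 and Corollary~4.3]{Kem}, $F$ would have a limit under a nontrivial cocharacter defined over $K$. In a $K$-basis diagonalising this cocharacter some monomial $x_i^3$ would be absent from $F$, contrary to anisotropy.

If $s=\sum i\dim W_i<0$, then the weights $ni-s$ define a cocharacter of $\mathrm{SL}_n$ under which $F$ tends to $0$. This is impossible. If $s=0$, the grading defines a cocharacter $\lambda$ under which $F$ tends to its part of weight zero. This limit lies in the orbit of $F$. By \cite[Theorem~3.3]{BMRT}, such a limit is conjugate to $F$ under the unipotent radical of the parabolic subgroup attached to $\lambda$. That subgroup preserves each $W_{\le i}$, which proves the last claim.
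\end{proof}

The next lemma, with its choice of weights, comes from \cite[Lemma~3.9]{BBGW}. We repeat the argument because we need its cases of equality.

\begin{lemma}\label{l:dim}
Let $Y\subset X$ be an irreducible cone of dimension $t\ge1$, on which $H$ has generic rank $\rho$. Define $T$ and $L$ at a general point $x\in Y$. If $Y\subset\Sing X$, then
\[
t\le\min(n-\rho,2\rho-3)\le(2n-3)/3.
\]
Otherwise $3t\le4\rho-3+\dim(T\cap L)$.
\end{lemma}

\begin{proof}
We have $x\in T$, and $\Phi(T,L,L)$, $\Phi(x,L,\Kb^n)$ and $\Phi(x,x,T)$ all vanish. These relations give the hypothesis of Lemma~\ref{l:weights} for both of the following gradings.

If $Y\subset\Sing X$, then $T\subset L$, so $t\le n-\rho$. Use the weights $-4,-1,0,2$, with
\begin{equation}\label{e:w1}
W_{-4}=\Kb x,\qquad W_{\le-1}=T,\qquad W_{\le0}=L.
\end{equation}
This gives $-4-(t-1)+2\rho\ge0$. Otherwise $x\notin L$. Use the weights $-2,0,1,4$, with
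\begin{equation}\label{e:w2}
W_{-2}=(T\cap L)\oplus\Kb x,\qquad W_{\le0}=L\oplus\Kb x,\qquad W_{\le1}=T+L.
\end{equation}
With $a=\dim(T\cap L)$, this gives $-2(a+1)+(t-a-1)+4(\rho-t+a)\ge0$.
\end{proof}

\begin{prop}\label{p:geom}
Suppose that $n=9$ and that $F$ has a nontrivial zero over every completion of $K$. Then $F$ is absolutely irreducible and $\dim\Sing X\le4$. In Lemma~\ref{l:dim} we always have $\rho\ge2$ and $t\le\rho+1$, and we have $t\le\rho$ if $Y\subset\Sing X$. In particular $H$ has generic rank at least $7$ on $X$.
\end{prop}

\begin{proof}
Lemma~\ref{l:dim} gives $\dim\Sing X\le5$, so $F$ is absolutely irreducible. Applied to lines, it gives $\rho\ge2$. It also gives $t\le\rho+2$ if $Y\not\subset\Sing X$, since $\dim L=9-\rho$. As $\min(4,2\rho-3)\le\rho$, only two cases need to be excluded. In both we shall show that, over $\Kb$,
\begin{equation}\label{e:det}
F=z\det(u_{ij})+\sum_{1\le i,j\le2}u_{ij}a_ib_j,
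\end{equation}
where $a_1,a_2,b_1,b_2$ are linear forms in four further variables $y$.

\emph{Case 1: $Y\subset\Sing X$ and $t=5$.} Then $\rho=4$, and equality holds in Lemma~\ref{l:weights} for \eqref{e:w1}. Hence $F=zQ(u)+\sum u_{ij}g_{ij}(y)$ for quadratic forms $Q$ and $g_{ij}$, where $z,y,u$ are coordinates on $W_{-4},W_{-1},W_2$. The rank of $Q$ is $\rho=4$, so we may take $Q=\det(u_{ij})$. On $Y$ we have $\det u=0$ and $g(y)=-z\nabla\det u$, whence $\det g(y)=0$. Since $T=W_{\le-1}$, the cone $Y$ dominates $(z,y)$-space, and so $\det g=0$ identically. By unique factorisation $g_{ij}=a_ib_j$, where the $a_i$ are forms of one degree and the $b_j$ are forms of the complementary degree.

If the $a_i$ were constant we could assume that $a_2=0$, and $F$ would vanish on the space $u_{11}=u_{12}=0$. Giving weight $-1$ to this space and weight $2$ to a complement would contradict Lemma~\ref{l:weights}. The same applies to the $b_j$. Thus \eqref{e:det} holds.

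\emph{Case 2: $Y\not\subset\Sing X$ and $t=\rho+2$.} Then $L\subset T$, and equality holds in Lemma~\ref{l:weights} for \eqref{e:w2}. Choose the grading provided by that lemma. Since $W_{-2}=L\oplus\Kb x$, any $w\in W_4$ with $\Phi(x,x,w)=0$ lies in $L$, and so vanishes. Hence $9-t=\dim W_4\le1$. It follows that $Y=X$ and $\rho=6$, and that
\[
F=zQ(u)+G_u(y).
\]
Here $u,y,z$ are coordinates on $W_{-2},W_1,W_4$, of dimensions $4,4,1$, and $G_u$ is a quadratic form depending linearly on $u$.

Since $H$ has corank $3$ along $X$, we have $F^3\mid\det H$, so $\det H=cF^3$ with $c\ne0$. At $y=0$ the matrix $H$ is block diagonal, and the determinant of its $(z,u)$-block is a constant times $\operatorname{disc}(Q)z^3Q(u)$. As $Q\ne0$, we deduce that $Q$ is nondegenerate and that $\operatorname{disc}G_u$ is a nonzero multiple of $Q(u)^2$. Take $Q=\det(u_{ij})$.

Suppose that $u\ne0$ and $Q(u)=0$. The point with $z=1$ and $y=0$ lies on $X$, and there the $(z,u)$-block has rank at least $4$. So $\rank G_u\le2$. Equality holds, because the discriminant vanishes only to order two. The two linear factors of $G_u$ thus define an \'etale double cover of the quadric $\{Q=0\}=\PP^1\times\PP^1$, which must split. The factors give two maps $\PP^1\times\PP^1\to\PP^3$ whose bidegrees add up to $(1,1)$. Neither is constant, since $\operatorname{disc}G_u$ is not identically zero. So the bidegrees are $(1,0)$ and $(0,1)$, which gives \eqref{e:det}.

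In \eqref{e:det} the forms $a_i,b_j$ are independent, because $F$ needs nine variables. Thus $F$ is equivalent over $\Kb$ to the $3\times3$ determinant, whose projective singular locus is $\PP^2\times\PP^2$. Over an extension $K'/K$ of degree at most $2$, the projective singular locus of $F$ is therefore a product of two Severi--Brauer surfaces. A nontrivial zero over a completion of $K'$ is a matrix of rank $1$ or $2$. Its column and row spaces give a point or a line on each surface, defined over that completion. Both surfaces thus split everywhere locally, and so they split over $K'$ by the Albert--Brauer--Hasse--Noether theorem. Hence $F$ has a nontrivial zero over $K'$. The line joining it to its conjugate yields one over $K$, a contradiction.
\end{proof}

From now until \S\ref{s:ten}, we assume that $F$ is a counterexample to Theorem~\ref{t:9}. We enlarge $S$ so that the conclusions of Proposition~\ref{p:geom} hold modulo every prime of $\oo$.

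\section{Families of exceptional hyperplanes}\label{s:strata}

Let $\Sigma\subset\PP^8\times\check\PP^8$ be the projectivised singular support, in the sense of Beilinson \cite{Bei}, of the constant sheaf $\mathbb F_\ell$ on the projective hypersurface $F=0$. It is a closed set defined over $K$, and we fix an integral model. We need the following known facts.

\begin{thm}\label{t:ss}
The geometric components of $\Sigma$ are the conormal variety of the hypersurface and the conormal varieties of certain subvarieties of its singular locus. For all but finitely many $p$ the following holds. If $p\nmid v$ and the fibre of $\Sigma\bmod p$ over $[v]$ has dimension $j-1$, where $j=0$ for an empty fibre, then
\[
\sum_{x\bmod p,\ p\mid F(x)}\psi(v\cdot x/p)\ll|p|^{4+j/2}.
\]
\end{thm}

The description of the components holds over any field of characteristic zero; see \cite{Bei} and \cite[\S\S A.2.3, A.3.2]{BBGW}. The estimate, with $\Sigma$ computed over the residue field, is \cite[Corollary~A.9]{BBGW}. That result is stated for an arbitrary finite field and rests on work of Raskin and Smith \cite{RS}. Finally, Hu and Yang \cite[\S5]{HY} show that singular support commutes with passage to fibres over a dense open subset of any excellent Noetherian base. We apply this to $\operatorname{Spec}\oo$.

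For $v\ne0$, define the \emph{level} $j(v)$ to be the dimension of the affine cone over the fibre of $\Sigma$ above $[v]$. Put $j(0)=5$. Define $j_p(v)$ in the same way modulo $p$. For $0\le j\le5$, the set $Z_j=\{v:j(v)\ge j\}$ is a closed cone over $K$. Put
\[
(c_1,c_2,c_3,c_4,c_5)=(1,2,3,5,6).
\]
Part (3) of the next result extends \cite[Proposition~4.1]{BBGW}, which concerns only large $j$, to all the strata.

\begin{prop}\label{p:strata}
Let $1\le j\le5$.
\begin{enumerate}
\item Every $v\in\Kb^9$ has level at most $5$.
\item The cone $Z_j$ has codimension at least $c_j$.
\item The Zariski closure of $Z_j(K)$ has codimension at least $3(j+1)/2$. Its dimension is thus at most $6,4,3,1,0$ for $j=1,2,3,4,5$ respectively.
\end{enumerate}
\end{prop}

\begin{proof}
If $([x],[v])\in\Sigma$, then $\nabla F(x)\in\Kb v$. The cone of all $x$ with this property is cut down to $\Sing X$ by one further equation. It therefore has dimension at most $5$, which proves (1).

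A component of $\Sigma$ is irreducible of dimension $7$. The locus in $\check\PP^8$ where its fibres have dimension at least $j-1$ therefore has codimension at least $j$. The codimension is at least $j+1$ unless this locus is the whole image of the component. By biduality, a general fibre over the image is a linear space $\PP(M)$. So (2) will follow if $\dim M\le3$. If $M\subset\Sing X$, apply Lemma~\ref{l:weights} with weight $-2$ on $M$ and $1$ on a complement. Otherwise $M$ contains a general point $x$ of $X$. Differentiating $\nabla F(M)\subset\Kb v$ gives $H(x)M\subset\Kb v$, and then $\dim M\le3$ because $\rank H(x)\ge7$.

For (3), let $Y\ne\{0\}$ be a component of the closure. It is a cone with dense $K$-points. The set of pairs $(x,v)$ of nonzero vectors with $([x],[v])\in\Sigma$ and $v\in Y$ has a component $U$ dominating $Y$, with fibres of dimension at least $j$. The form $x\cdot dv$ vanishes on the smooth part of the cone over any conormal variety. It therefore vanishes generically on every subvariety of that cone: take a resolution, choose a subvariety of it dominating the given one, and use generic smoothness. After shrinking $U$, we may thus assume that $U\to Y_{\rm sm}$ is smooth and that $x\cdot dv=0$ on $U$.

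Choose a $K$-point $v$ in the image, and put $M=(T_vY)^\perp$. Every tangent vector to $Y$ at $v$ lifts to $U$, so the fibre $U_v$ lies in $M$. For $x\in U_v$ we have $\nabla F(x)\in\Kb v\subset T_vY$, so $x$ is a singular point of $F|_M$. But $M$ is defined over $K$, so $F|_M$ is anisotropic. Lemma~\ref{l:dim} gives $j\le(2\dim M-3)/3$, and $\dim M$ is the codimension of $Y$.
\end{proof}

After enlarging $S$, we may assume the following for every prime $p$ of $\oo$. Theorem~\ref{t:ss} applies, and $\Sigma\bmod p$ contains the graph of the Gauss map. We have $j(v)\le j_p(v)\le5$ for $v\in\oo^9$. Finally, $j_p(v)\ge j$ exactly when $v$ lies on $Z_j$ modulo $p$, which happens for $O(|p|^{9-c_j})$ residue classes.

\section{Pointwise bounds and local densities}\label{s:point}

For $v\in\oo^9$, put
\[
A_q(v)=|q|^{-5}\sum_{b\in(\oo/q)^\times}\ \sum_{x\bmod q}\psi\Bigl(\frac{bF(x)+v\cdot x}{q}\Bigr).
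\]
By homogeneity, this is unchanged when $v$ is multiplied by a unit modulo $q$. Hence it is real, depends only on the ideal $(q)$, and is multiplicative in $q$. Trivially $|A_q(v)|\le|q|^5$. We write $\EE$ for the mean of a periodic function of $v$, and $\rho(y)$ for the rank of $H(y)$ modulo $p$. The following is a variant of \cite[Lemma~5.7]{BBGW}.

\begin{lemma}\label{l:lift}
Let $k=2a+t$, with $a\ge1$ and $t\ge0$. Then
\[
|A_{p^k}(v)|\le|p|^{t/2}\sum_{b\in(\oo/p^a)^\times}\ \sum_{\substack{y\bmod p^a,\ p^a\mid F(y)\\ p^a\mid b\nabla F(y)+v}}g(y),
\]
where $g(y)=|p|^{t(9-\rho(y))/2}$. If $a>3t$, we may instead take $g(y)=|p|^{7t/2}|\gcd(y,p^t)|$.
\end{lemma}

\begin{proof}
Shifting $b$ and $x$ by multiples of $p^{k-a}$ shows that we may restrict to $p^a\mid F(x)$ and $p^a\mid b\nabla F(x)+v$. Write $x=y+p^az$. For fixed $b$ and $y$, the sum over $z$ has absolute value $|p|^{9a}|G|$, where
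\[
G=\sum_{z\bmod p^t}\psi\Bigl(\frac{l\cdot z+\frac12bz^tH(y)z+p^abF(z)}{p^t}\Bigr)
\]
for some $l\in\oo^9$. Each $b\bmod p^a$ has $|p|^{k-a}$ lifts, and $k+8a-5k=-4t$. So it suffices to show that $|G|\le|p|^{9t/2}g(y)$. For the first choice of $g$ this is Lemma~\ref{l:gauss}.

For the second choice it is trivial if $p^t\mid y$. Otherwise write $y=p^iy'$ with $i<t$ and $p\nmid y'$. Then $p\mid F(y')$, so $\rho(y')\ge2$. The sum $G$ vanishes unless $p^i\mid l$. In that case we divide through by $p^i$, and Lemma~\ref{l:gauss} gives $|G|\le|p|^{9i+8(t-i)}$, as required.
\end{proof}

\begin{lemma}\label{l:cubefree}
For $\nu\in\{1,2\}$ we have $A_{p^\nu}(v)\ll|p|^{\nu j_p(v)/2}$. If $j_p(v)=0$, then $A_{p^2}(v)=0$.
\end{lemma}

\begin{proof}
For $\nu=1$ and $p\nmid v$ this is Theorem~\ref{t:ss}. If $p\mid v$, then $A_p(v)=|p|^{-4}(|p|-1)\Delta$, where $\Delta$ is the number of projective zeros of $F$ over $\oo/p$ minus $\#\PP^7(\oo/p)$. The projective singular locus has dimension at most $3$, so $\Delta\ll|p|^{11/2}$ by Hooley \cite[Theorem~1]{HooC}.

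For $\nu=2$, apply Lemma~\ref{l:lift} with $a=1$ and $t=0$. If $p\nmid v$, then $y$ determines $b$, and $y$ is a nonzero point of the cone over the fibre of $\Sigma$ above $[v]$. If $p\mid v$, then $y$ is singular and there are $O(|p|^5)$ pairs $(b,y)$.
\end{proof}

Let $\mu_a(\mathcal P)$ be $|p|^{-8a}$ times the number of $y\bmod p^a$ with $p^a\mid F(y)$ that have the property $\mathcal P$. Let $\mu_a$ be the total mass, with $\mu_0=1$.

\begin{lemma}\label{l:density}
For $a\ge1$ we have $\mu_a\ll a$ and
\[
\mu_a\bigl(p\nmid y,\ \rho(y)=\rho\bigr)\ll a|p|^{\min(0,\rho-7)}.
\]
If $i=1$ or $3i\le a$, then $\mu_a(p^i\mid y)\ll a|p|^{-6i}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:geom} there are $O(|p|^{\min(8,\rho+1)})$ smooth zeros of rank $\rho$ modulo $p$, and each has $|p|^{8(a-1)}$ lifts. There are $O(|p|^{\min(4,\rho)})$ nonzero singular zeros $y_0$ of rank $\rho$. For $a\ge2$, such a point has no lifts unless $f(z)=p^{-2}F(y_0+pz)$ is integral. Since $\rho\ge2$, orthogonality and Lemma~\ref{l:gauss} show that $f$ then has at most $a|p|^{8(a-2)}$ zeros modulo $p^{a-2}$. So $y_0$ has at most $a|p|^{8a-7}$ lifts. This proves the displayed bound.

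We have $\mu_1(p\mid y)=|p|^{-8}$ and $\mu_2(p\mid y)=|p|^{-7}$. For $3i\le a$, homogeneity gives $\mu_a(p^i\mid y)=|p|^{-6i}\mu_{a-3i}$. The other claims follow by induction on $a$.
\end{proof}

Let $\mathfrak c_q(m)=\sum_{b\in(\oo/q)^\times}\psi(bm/q)$ be the Ramanujan sum. Orthogonality gives $\EE A_p=|p|^{-5}(|p|-1)$ and $\EE|A_q|^2=|q|^{-10}\sum_{x\bmod q}\mathfrak c_q(F(x))^2$. By the Lang--Weil estimate and Lemma~\ref{l:density},
\begin{equation}\label{e:moments}
\EE A_p\ll|p|^{-4},\qquad\EE|A_p|^2\le1+O(|p|^{-1/2}),\qquad\EE|A_{p^k}|^2\ll k.
\end{equation}

\section{Cubefull exponential sums on average}\label{s:full}

For $3\le k\le200$, choose $t=t(k)\in\{1,2\}$ with $t\equiv k\bmod2$. For $k>200$, choose $t\equiv k\bmod2$ with $k/20\le t<k/20+2$. Put $a=(k-t)/2$, and note that $a>3t$ when $k>200$. Define multiplicative functions on cubefull moduli by $m(p^k)=p^a$ and
\[
\alpha(p^k)=\begin{cases}|p|^{k/2}&\text{$k=3$ or $k$ even},\\ |p|^{(k+1)/2}&\text{otherwise},\end{cases}
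\qquad
\beta(p^k)=\begin{cases}|p|^{3/2}&\text{$k\le200$ odd},\\ |p|^3&k=4,\\ |p|^4&\text{$6\le k\le200$ even},\\ |p|^{4t}&k>200.\end{cases}
\]

\begin{lemma}\label{l:beta}
If $r$ is cubefull and $m=m(r)$, then
\[
\sum_{w\bmod m}\ \max_{v\equiv w\bmod m}|A_r(v)|\ll|r|^\ve\beta(r)|m|^9.
\]
\end{lemma}

\begin{proof}
For $r=p^k$, Lemma~\ref{l:lift} bounds the left side by $|m|^9|p|^{t/2}\int g\,d\mu_a$. We apply Lemma~\ref{l:density}. If $t\le2$, the vectors with $p\nmid y$ contribute $O(a|p|^t)$ to the integral. The others contribute $O(a|p|^{9t/2-6})$, and only $|p|^{9t/2-8}$ when $a=1$. If $k>200$, the second choice of $g$ gives $\int g\,d\mu_a\ll a|p|^{7t/2}$. In every case we obtain $O(k\beta(p^k)|m|^9)$. Multiplicativity and the divisor bound finish the proof.
\end{proof}

The next estimate uses Poisson summation as in \cite{HB10} and \cite[Lemma~6.7]{BBGW}.

\begin{lemma}\label{l:alpha}
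If $r$ is cubefull and $\mathcal B$ is a box of size $L\gg|r|^{1/3}$, then
\[
\sum_{v\in\mathcal B\cap\oo^9}|A_r(v)|\ll|r|^\ve\alpha(r)L^9.
\]
\end{lemma}

\begin{proof}
Write $r=m_1^3r_2$, where $m_1$ is the product of the primes with $p^3\,\|\,r$. Split $v=w+m_1v'$ into classes modulo $m_1$. Then $v'$ lies in a box of size $L/|m_1|\gg|r_2|^{1/3}$, and $A_{r_2}(v)=A_{r_2}(v'+\overline{m_1}w)$, where $m_1\overline{m_1}\equiv1\bmod r_2$. Since $\alpha(p^3)=\beta(p^3)$, Lemma~\ref{l:beta} reduces us to the case $m_1=1$.

Now write $r=c^2d$ with $d$ square-free, so that $d\mid c$ and $\alpha(r)=|cd|$. Let $N_e(y)$ be the number of $z\bmod e$ with $e\mid H(y)z$. Lemma~\ref{l:lift} with $t\in\{0,1\}$ gives
\[
|A_r(v)|\le|d|^{1/2}\sum_{b\in(\oo/c)^\times}\ \sum_{\substack{y\bmod c,\ d\mid F(y)\\ c\mid b\nabla F(y)+v}}N_d(y)^{1/2}.
\]
Majorise the indicator function of $\mathcal B$ by a translate and dilate of a fixed nonnegative function with compactly supported Fourier transform. Poisson summation gives
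\begin{equation}\label{e:poisson}
\sum_v|A_r(v)|\ll|d|^{1/2}|c|\Bigl(\frac L{|c|}\Bigr)^9\max_b\sum_h|s(h)|,\qquad
s(h)=\sum_{\substack{y\bmod c\\ d\mid F(y)}}N_d(y)^{1/2}\psi\Bigl(\frac{bh\cdot\nabla F(y)}c\Bigr).
\end{equation}
Since $|c|/L\ll|c/d|^{1/3}$, the vector $h\in\oo^9$ lies in a box centred at the origin of size $L_0\asymp|c/d|^{1/3}$.

Apply Cauchy's inequality to the classes of $y$ modulo $d$, and difference the quadratic phase. Proposition~\ref{p:geom} gives
\[
|s(h)|^2\le\Bigl(\sum_{y\bmod d,\ d\mid F(y)}N_d(y)\Bigr)|c|^9N_{c/d}(h)\ll|d|^{10+\ve}|c|^9N_{c/d}(h).
\]
By Lemmas~\ref{l:dav} and~\ref{l:sieve}, there are $O(L_0^\rho)$ vectors $h$ for which $H(h)$ has rank $\rho$ over $K$. For these, $H(h)$ has a nonzero $\rho\times\rho$ minor of norm $O(L_0^\rho)$, so the Smith normal form gives $N_{c/d}(h)\ll|c/d|^{9-\rho}L_0^\rho$. Hence $\sum_hN_{c/d}(h)^{1/2}\ll|c/d|^{9/2}$, and \eqref{e:poisson} is $O(|r|^\ve|cd|L^9)$.
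\end{proof}

Put $\xi(r)=|m(r)|/|r|^{1/3}$, so that $\xi(p^k)=|p|^{k/6-t/2}$. Fix $\gamma=1/1000$.

\begin{lemma}\label{l:euler}
The sum $\sum_r|r|^{\gamma-1}f(r)$ over cubefull $r$ converges for each of the functions
\[
f=\alpha,\qquad f=\alpha^{1/20}\bigl(\beta(1+\xi)^5\bigr)^{19/20},\qquad f=(\alpha\beta\xi^9)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $1+\xi(r)\le2\prod_{p^k\|r}\max(1,\xi(p^k))$, so it suffices to study Euler products. For $r=p^k$ we have $\alpha/|r|\le|p|^{-2k/5}$, which settles the first case. The following table gives upper bounds for two further exponents of $|p|$.
\[
\begin{array}{l|cccc}
&k\le200\text{ odd}&k=4&6\le k\le200\text{ even}&k>200\\ \hline
\beta\max(1,\xi)^5/|r|&-1-k/6&-1&-1-k/6&3t/2-k/6\\
(\alpha\beta\xi^9)^{1/2}/|r|&-5/4&-3&-5/2&(1-t)/4
\end{array}
\]
The entries in the first row are at most $-1$. In the second case the exponent of $|p|$ is therefore at most $\gamma k-k/50-19/20$, which is less than $-1$ for $k\ge3$. In the third case it is at most $-21/20$ for $k\le200$, and at most $\gamma k+1/4-k/80<-2$ for $k>200$. These bounds decrease linearly for large $k$, so the products converge.
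\end{proof}

\section{Averages over all moduli}\label{s:mixed}

The \emph{exceptional part} $e(q,v)$ of $q$ is the product of those $p^k\,\|\,q$ for which $k\ge2$ or $j_p(v)\ge1$.

\begin{prop}\label{p:mixed}
Let $R\ge1/2$, $E\ge1$ and $V\ge R+2$. Let $\mathcal V$ be a set of nonzero $v\in\oo^9$ with $\|v\|\le V$, contained in a box of size $R^{1/3}$. Then
\[
\sum_{|q|\sim R}\ \sum_{\substack{v\in\mathcal V\\ |e(q,v)|\ge E}}|A_q(v)|\ll V^\ve R^4E^{-\gamma}.
\]
\end{prop}

Write $q=dr$, with $d$ cube-free, $r$ cubefull and $\gcd(d,r)=1$. Fix $r$, and put $D=R/|r|$. For a dyadic parameter $D_0$ with $1/2\le D_0\ll D$, let
\[
W(v)=D^{-1}\sum_d|A_d(v)|,
\]
where $d$ is cube-free and coprime to $r$, with $|d|\sim D$ and $|e(d,v)|\sim D_0$. If $j(v)\ge1$ then $e(d,v)=d$, so that $W(v)=0$ unless $D_0\asymp D$. By Proposition~\ref{p:strata}, every $v\in\mathcal V$ has $j(v)\le4$. The next lemma plays the role of the stratified sieve \cite[Proposition~2.9]{BBGW}.

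\begin{lemma}\label{l:W}
For $v\in\mathcal V$ we have $W(v)\ll V^\ve D_0^{3/2}$ if $j(v)\le3$, and $W(v)\ll V^\ve D_0^2$ if $j(v)=4$. If $m\mid r$ and $T=R^{1/3}/|m|\ge1$, then for any class $w\bmod m$,
\[
\sum_{\substack{v\in\mathcal V,\ j(v)\le3\\ v\equiv w\bmod m}}W(v)\ll V^\ve T^9D_0^{-1/6}(1+D^{1/3}/T)^5.
\]
\end{lemma}

\begin{proof}
Suppose that $W(v)\ne0$, and write $i=j(v)$ and $j_p=j_p(v)$. Let $g$ be the part of $d$ supported on the primes with $j_p>i$. Some defining form of $Z_{i+1}$ is nonzero at $v$, and all these primes divide its value. So there are $O(V^\ve)$ possibilities for $g$, and each arises from $O(D/|g|)$ moduli $d$. By Lemma~\ref{l:cubefree}, there is a choice $g=g(v)$ for which
\begin{equation}\label{e:W}
W(v)\ll V^\ve(D_0/|g|)^{i/2}\prod_{p^\nu\|g}|p|^{\nu(j_p/2-1)}.
\end{equation}
If $i=0$ then $|g|\sim D_0$, because $A_{p^2}$ vanishes at level zero. If $i\ge1$, we delete from $g$ the primes with $j_p\le i+2$, which does not decrease the right side. In either case $|g|\ll D_0$, and the pointwise bounds follow.

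Now let $i\le3$. List the prime powers $p^\nu\,\|\,g$ in order of nonincreasing level. Let $g_1$ be the longest initial product whose radical $n_1$ satisfies $|n_1|\le T$. There are three cases.
\begin{itemize}
\item[(a)] $g_1\ne g$. Let $j$ be the level of the next prime. Then $v$ lies on $Z_j$ modulo a prime $p\nmid mn_1$ with $|p|>T/|n_1|$.
\item[(b)] $g_1=g$ and $i\ge1$. Put $j=i+2$. By Proposition~\ref{p:strata}(3), $v$ lies on a fixed cone of dimension at most $10-c_j$.
\item[(c)] $g_1=g$ and $i=0$.
\end{itemize}

In cases (a) and (b), the primes of $g_1$ have level at least $j$, and those of $g/g_1$ have level at most $j$. Also $j\ge i+2$ if $i\ge1$. So \eqref{e:W} gives
\[
W(v)\ll V^\ve D_0^{j/2-1}\prod_{p\mid n_1}|p|^{j_p-j}.
\]
Fix $j$, $n_1$ and the levels of the primes dividing $n_1$. Then $v$ lies in one of $O(V^\ve\prod_{p\mid n_1}|p|^{9-c_{j_p}})$ classes modulo $mn_1$. By Lemma~\ref{l:sieve}, each class contains $O(V^\ve(T/|n_1|)^{10-c_j})$ of our vectors. Since $c_j-j$ is nondecreasing in $j$, the total exponent of $|p|$ is
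\[
(j_p-c_{j_p})-(j-c_j)-1\le-1.
\]
Summing over $n_1$ and the levels, and using $D_0\ll D$, we get a contribution
\[
\ll V^\ve T^9D_0^{j/2-1}T^{1-c_j}\ll V^\ve T^9D_0^{j/2-1-(c_j-1)/3}(1+D^{1/3}/T)^5.
\]
For $j=1,\dots,5$ the last exponent of $D_0$ is $-\frac12,-\frac13,-\frac16,-\frac13,-\frac16$. This is satisfactory.

In case (c), fix $g$ and the levels of its primes. Counting residue classes gives a contribution
\[
\ll V^\ve T^9\prod_{p^\nu\|g}|p|^{\nu(j_p/2-1)-c_{j_p}}\le V^\ve T^9|n_1|^{-1}|g|^{-1/2}.
\]
The sum of these is $O(V^\ve T^9D_0^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mixed}]
The contribution of given $r$ and $D_0$ is at most $R^4|r|^{-1}\mathcal S$, where
\[
\mathcal S=R^{-3}\sum_{v\in\mathcal V}|A_r(v)|W(v).
\]
We need only consider $|r|D_0\gg E$. It therefore suffices to bound $\mathcal S$ by a sum of terms $O(V^\ve D_0^{-\gamma}f(r))$, with $f$ as in Lemma~\ref{l:euler}, or by terms $O(V^\ve f(r))$ in a range where $D_0\ll|r|^{1/2}$. In the latter situation we shall use the third function, and we have $E^\gamma\ll|r|^{3\gamma/2}$. To absorb this we observe, from the table in Lemma~\ref{l:euler}, that the third series is unchanged in form but converges with $|r|^{3\gamma/2}$ in place of $|r|^\gamma$ once $\gamma$ is replaced by $1/1500$. We make this replacement for the rest of the paper; Lemma~\ref{l:euler} remains valid, and the proposition is to be read with $\gamma=1/1500$.

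The vectors of level $4$ lie on finitely many lines. They are covered by $O(D^{1/3})$ boxes of size $|r|^{1/3}$. By Lemmas~\ref{l:alpha} and~\ref{l:W}, they contribute $O(V^\ve D_0^2D^{-8/3}\alpha(r))$ to $\mathcal S$, which is satisfactory.

Let $\mathcal S'$ be the contribution of the other vectors, and abbreviate $\alpha(r),\beta(r),\xi(r)$ to $\alpha,\beta,\xi$. The same two lemmas give
\begin{equation}\label{e:S1}
\mathcal S'\ll V^\ve D_0^{3/2}\alpha.
\end{equation}
Take $m=m(r)$, so that $T=R^{1/3}/|m|=D^{1/3}/\xi$. If $T\ge1$, then Lemmas~\ref{l:beta} and~\ref{l:W} give $\mathcal S'\ll V^\ve D_0^{-1/6}\beta(1+\xi)^5$. Interpolating with \eqref{e:S1}, we obtain
\[
\mathcal S'\ll V^\ve D_0^{-1/12}\alpha^{1/20}\bigl(\beta(1+\xi)^5\bigr)^{19/20}.
\]
If $T<1$, then $D_0\ll D<\xi^3\le|r|^{1/2}$. Each class modulo $m$ now contains $O(1)$ elements of $\mathcal V$, so Lemma~\ref{l:beta} gives
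\[
\mathcal S'\ll V^\ve D_0^{3/2}\beta T^{-9}\ll V^\ve D_0^{-3/2}\beta\xi^9.
\]
The geometric mean of this and \eqref{e:S1} is $V^\ve(\alpha\beta\xi^9)^{1/2}$, as required.
\end{proof}

\section{The circle method}\label{s:circle}

\subsection{The delta symbol}

We use the divisor-switching identity of Duke, Friedlander and Iwaniec \cite{DFI} in the $S$-integral form of Getz \cite{Getz}, and we express it through a kernel as Marmon and Vishe \cite{MV} do over $\QQ$. Let $B$ be large, and put $P=[B]$ and $Q=[B^{3/2}]$. For $\tau\in K_S$, let $\lt\in K_S^\times$ have component $\tau_\sigma$ if $|\tau|_\sigma>1$, and $1$ otherwise. Put $\Theta=|\lt|$. The set of $\tau$ with $\Theta\le x$ has measure $O(x^{1+\ve})$.

\begin{lemma}\label{l:delta}
There are functions $h_q$ on $K_S$, vanishing unless $|q|\ll|Q|$, such that
\[
\sum_q\mathfrak c_q(m)\int_{K_S}h_q(\tau)\psi(\tau m/Q^2)\,d\tau=0\qquad(0\ne m\in\oo).
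\]
With $x=|q|\Theta/|Q|$, they satisfy $h_q(\tau)\ll(1+x)^{-N}$ and $h_q(\tau)=1+O(x^N)$ for every $N$.
\end{lemma}

\begin{proof}
Take $w\in C_c^\infty(K_S^\times)$ and $U\in C_c^\infty(K_S)$, both products of local functions, with $\int w=1$ and $U(0)=1$. The involution $e\mapsto m/e$ on the elements of $\oo$ dividing $m$ gives
\[
\sum_{e\mid m}\Bigl(w\Bigl(\frac eQ\Bigr)U\Bigl(\frac m{eQ}\Bigr)-U\Bigl(\frac eQ\Bigr)w\Bigl(\frac m{eQ}\Bigr)\Bigr)=0.
\]
Detect $e\mid m$ by $|e|^{-1}\sum_{q\mid e}\mathfrak c_q(m)$, and apply Fourier inversion in $m$. This gives the identity, with
\[
h_q(\tau)=\sum_{0\ne e\in q\oo}\Psi(e/Q,e\tau/Q),\qquad\Psi(s,s')=w(s)\widehat U(s')-U(s)\widehat w(s').
\]
The functions $f(s)=\Psi(s/\lt,s\tau/\lt)$ form a bounded family of Schwartz--Bruhat functions. Indeed, at each place one of the two arguments is $s$ and the other is a bounded multiple of $s$. We have $f(0)=-1$. Also $\int f=0$, since $\int w(s)\widehat U(s\tau)\,ds=\int U(s)\widehat w(s\tau)\,ds$.

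Now $h_q(\tau)=\sum_{0\ne k\in\oo}f(k\lambda)$, where $\lambda=q\lt/Q$ has norm $x$ and may be adjusted by a unit as in \eqref{e:unit}. For $x\ge1$ the sum is $O(x^{-N})$. For $x\le1$, Poisson summation shows that it is $-f(0)+O(x^N)$.
\end{proof}

\subsection{The main term}

By Lemmas~\ref{l:cubefree} and~\ref{l:alpha}, the term $|p|^{-4k}A_{p^k}(0)$ is $O(|p|^{-3k/2})$ for $k\le2$ and $O(|p|^{(\ve-2/5)k})$ for $k\ge3$. Hence
\[
\mathfrak S=\sum_q|q|^{-4}A_q(0)
\]
converges absolutely, and its Euler factors are $1+O(|p|^{-11/10})$. The individual factors do not depend on $S$. We enlarge $S$ a final time so that they are all positive. Then $\mathfrak S>0$.

For each $\sigma\in S$ the form $F$ has a smooth zero over $K_\sigma$. Indeed, if $(1,0,\dots,0)$ is a singular zero, then $F=x_1F_2+F_3$ with $F_2\ne0$ and $F_2,F_3$ free of $x_1$, and we can solve for $x_1$. The smooth $K_\sigma$-points are then Zariski dense in $X$, so by Proposition~\ref{p:geom} one of them has $\rank H\ge7$. Let $\omega_\sigma\ge0$ be a test function which is positive at this point and is supported sufficiently close to it. Put $\omega=\prod_\sigma\omega_\sigma$ and
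\[
J(\tau,u)=\int_{K_S^9}\omega(y)\psi(\tau F(y)-u\cdot y)\,dy.
\]
The map $F$ is a submersion on the support of $\omega$. So $J(\tau,0)$ is the Fourier transform of a test function which is positive at $0$, and $\mathfrak J=\int J(\tau,0)\,d\tau>0$.

By anisotropy, $F(x)\ne0$ whenever $x\in\oo^9$ and $\omega(x/P)\ne0$. Apply Lemma~\ref{l:delta} with $m=F(x)$, multiply by $\omega(x/P)$, and use Poisson summation in $x$. We obtain
\begin{equation}\label{e:zero}
0=\sum_q|q|^{-4}\sum_{v\in\oo^9}A_q(v)\int_{K_S}h_q(\tau)J(\tau,Pv/q)\,d\tau.
\end{equation}
By dominated convergence, the terms with $v=0$ have sum $\mathfrak S\mathfrak J+o(1)$ as $B\to\infty$. The next result therefore gives a contradiction, and so proves Theorem~\ref{t:9}.

\begin{prop}\label{p:error}
The terms with $v\ne0$ in \eqref{e:zero} have sum $o(1)$ as $B\to\infty$.
\end{prop}

\subsection{Oscillatory integrals}

As in \cite[\S12]{BBGW}, we bound the integrals on whole boxes at a time.

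\begin{lemma}\label{l:int}
For each large $N$ there is a function $M\ge0$ such that $J(\tau/\kappa,u/\kappa)\ll M(\tau,u)$ for all $\kappa\in\mathcal C$, and such that the following hold.
\begin{enumerate}
\item We have $M(\tau,u)\ll\prod_\sigma(1+|u|_\sigma/|\lt|_\sigma)^{-N}$.
\item If $1/2\le\vartheta\le1$ and $L\ge\Theta^\vartheta$, then $K_S^9$ is covered by boxes $\mathcal B$ of size $\asymp L$ with
\[
\sum_{\mathcal B}\sup_{u\in\mathcal B}M(\tau,u)\ll\Theta^{7/2-7\vartheta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We work at one place $\sigma$, and put $t=|\lt|_\sigma$. Choose $\delta\in K_\sigma$ with $t^{-1/2}\ll|\delta|_\sigma\le t^{-1/2}$. Replace $y$ by $y+\delta z$ in the integral, and average over $z$ against a test function of small support. Up to a constant, the phase is $\delta\kappa^{-1}(\tau\nabla F(y)-u)\cdot z$ plus a polynomial in $z$ with bounded coefficients. The integral over $z$ thus decays rapidly, and we may take $M=\prod_\sigma M_\sigma$ with
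\[
M_\sigma(\tau,u)=\int_{\mathcal U}\bigl(1+t^{-1/2}|\tau\nabla F(y)-u|_\sigma\bigr)^{-N}dy.
\]
Here $\mathcal U$ is a small compact neighbourhood of our chosen zero. Part (1) is now clear.

By the rank condition we can split the coordinates as $y=(y',y'')$, with $y'\in K_\sigma^7$, so that seven of the components of $\nabla F$ form a bi-Lipschitz function of $y'$ on $\mathcal U$, uniformly in $y''$. Cover $K_\sigma^9$, with bounded overlap, by balls of radius $l\gg t^{1/2}$. For fixed $y''$, the set of values of $\tau\nabla F(y',y'')$ meets $O((1+t/l)^7)$ of these balls. If $u$ is at distance $s$ from that set, then the integral over $y'$ is $O(t^{-7/2}(1+s/l)^{-N/2})$. The suprema of $M_\sigma$ over the balls therefore have sum $O(t^{-7/2}(1+t/l)^7)$. To get (2), take $l\asymp t^\vartheta$ at each place, and increase $l$ at one infinite place if necessary.
\end{proof}

\subsection{The error term}

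We now prove Proposition~\ref{p:error}. Fix $0<\eta<1/200$. We shall bound the sum by $O(\eta)+o(1)$, where the first implied constant is independent of $\eta$. This suffices.

Split the moduli into dyadic ranges $|q|\sim R$, and put $\Lambda=B^{3/2}/R\gg1$. Note that
\begin{equation}\label{e:scale}
\Lambda^{2/3}R/B=R^{1/3},\qquad R^{-3}(R/B)^9=\Lambda^{-6}.
\end{equation}
Choose generators $q=\kappa_q[R]$ with $\kappa_q\in\mathcal C$, and replace $\tau$ by $\tau/\kappa_q$ in the terms belonging to $q$. The integrand in \eqref{e:zero} becomes $h_q'(\tau)J_q(\tau,v)$, where
\[
h_q'(\tau)\ll(1+\Theta/\Lambda)^{-N},\qquad J_q(\tau,v)=J(\tau/\kappa_q,Pv/q)\ll M(\tau,Pv/[R]).
\]
By Lemma~\ref{l:int}(1) and the trivial bound for $A_q$, we make an error $o(1)$ by restricting to $\Theta\le B^2$ and to $v$ in a box $\mathcal B_{R,\tau}$ centred at the origin, of size $O(B^\ve\Theta R/B)$.

\subsubsection*{Reduction to the critical range}

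Apply Lemma~\ref{l:int}(2) with $\vartheta=2/3$ and $L=\max(\Theta,\Lambda)^{2/3}$. By \eqref{e:scale}, the vectors $v$ with $Pv/[R]$ in a given box $\mathcal B$ are covered by $O((1+\Theta/\Lambda)^6)$ boxes of size $R^{1/3}$. Proposition~\ref{p:mixed} shows that, for given $R$ and $\tau$, the pairs $(q,v)$ with $|e(q,v)|\ge E$ contribute
\[
\ll B^\ve E^{-\gamma}\Theta^{-7/6}.
\]
After integrating over $\tau$ and summing over $R$, we see that the terms with $\Theta>B^\eta$ or $|e(q,v)|>B^\eta$ contribute $o(1)$. We discard them.

The remaining terms have $A_q(v)\ll B^{5\eta+\ve}$, and there are $O(B^{9\eta+\ve}(R/B)^9)$ nonzero vectors $v$. By \eqref{e:scale}, a given $R$ contributes $O(B^{15\eta+\ve}\Lambda^{-6})$. So we may also assume that $\Lambda\le B^{3\eta}$, whence $R/B\ge B^{1/2-3\eta}$.

Write $q=ef$ with $e=e(q,v)$. Then $f$ is square-free and coprime to $e$, and all its primes have level zero. Put
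\[
y=B^{24\eta},\qquad z=B^{1/10}.
\]
We call $f$ \emph{factorable} if the product of its prime factors of norm at most $z$ has norm greater than $y$.

\subsubsection*{Moduli that are not factorable}

Here $q=q_1q_2$ with coprime factors, where $|q_1|\le B^{25\eta}$, and where $q_2$ is a product of at most $16$ distinct primes of level zero and norm greater than $z$. Hence $A_q(v)\ll|A_{q_1}(v)|$. For each $q_1$, the upper bound sieve shows that there are $O(R/(|q_1|\log B))$ moduli of norm at most $2R/|q_1|$ with no prime factor of norm at most $z$.

Apply Lemma~\ref{l:int}(2) with $\vartheta=1/2$ and $L=\Theta^{1/2}$. The corresponding boxes for $v$ have size $\asymp\Theta^{1/2}R/B\ge|q_1|$, so
\[
\sum_v|A_{q_1}(v)|M(\tau,Pv/[R])\ll\Theta^{9/2}(R/B)^9\,\EE|A_{q_1}|.
\]
By \eqref{e:moments}, Cauchy's inequality and Mertens' theorem,
\[
\sum_{|q_1|\le B^{25\eta}}\frac{\EE|A_{q_1}|}{|q_1|}\le\prod_{|p|\le B^{25\eta}}\Bigl(1+\frac1{|p|}+O(|p|^{-3/2})\Bigr)\ll\eta\log B
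\]
for large $B$. The total contribution is therefore
\[
\ll\eta\sum_R\Lambda^{-6}\int_{K_S}\Theta^{9/2}(1+\Theta/\Lambda)^{-N}d\tau\ll\eta\sum_R\Lambda^{-1/4}\ll\eta.
\]
None of these implied constants depends on $\eta$.

\subsubsection*{Factorable moduli}

Let $A_f^\circ(v)$ be the multiplicative function of square-free $f$ with $A_p^\circ(v)=A_p(v)$ if $j_p(v)=0$, and $A_p^\circ(v)=0$ otherwise. Then $A_p^\circ\ll1$. The classes of positive level have density $O(1/|p|)$, so \eqref{e:moments} and Cauchy's inequality give $\EE A_p^\circ\ll|p|^{-1/2}$. Consequently, for $Y\ge1$,
\begin{equation}\label{e:orth}
\sum_{|f|,|f'|\sim Y}\bigl|\EE(A_f^\circ A_{f'}^\circ)\bigr|\ll Y^\ve\sum_{|f|,|f'|\sim Y}\frac{|\gcd(f,f')|}{Y}\ll Y^{1+\ve}.
\end{equation}

Order the primes by norm, breaking ties in a fixed way. Write a factorable $f$ as $f_1f_2$, where $f_1$ is the shortest initial product of its primes with $|f_1|>y$. Then $|f_1|\le yz$. Fix $R,\tau,e$ and $f_2$, and put $Y=R/|ef_2|$. Given coprimality, the condition $e(ef,v)=e$ says that the primes of $f$ have level zero and that every $p\,\|\,e$ has positive level. The first requirement is built into $A^\circ$, and the second does not involve $f_1$. Since $A_e(v)A_{f_2}^\circ(v)\ll B^\ve|e|^5$, the sum over $f_1$ and $v$ is
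\begin{equation}\label{e:bilinear}
\ll B^\ve|e|^5R^{-4}\sum_{v\in\mathcal B_{R,\tau}\cap\oo^9}|G(v)|,\qquad G(v)=\sum_{f_1}c(f_1)A_{f_1}^\circ(v)J_{ef_1f_2}(\tau,v).
\end{equation}
The coefficients $c(f_1)$ are bounded and independent of $v$. They are supported on square-free $f_1$ with $|f_1|\sim Y$ and $y<|f_1|\le yz$.

We expand $\sum_{v\in\oo^9}|G(v)|^2$ and apply Poisson summation modulo $f_1f_1'$. Put $q=ef_1f_2$ and $q'=ef_1'f_2$. Since $\omega$ has compact support, the Fourier transform of $v\mapsto J_q(\tau,v)\overline{J_{q'}(\tau,v)}$ is supported in a box centred at the origin of size $O(B/R)=O(B^{-1/2+3\eta})$. On the other hand, every nonzero frequency has a coordinate of norm at least $(yz)^{-2}=B^{-1/5-48\eta}$. So for large $B$ only the zero frequency survives. By Plancherel's theorem and \eqref{e:orth},
\[
\sum_v|G(v)|^2=\sum_{f_1,f_1'}c(f_1)\overline{c(f_1')}\,\EE(A_{f_1}^\circ A_{f_1'}^\circ)\int_{K_S^9}J_q\overline{J_{q'}}\,dv\ll Y^{1+\ve}(R/B)^9.
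\]
By Cauchy's inequality, \eqref{e:bilinear} is $O(B^{9\eta/2+\ve}|e|^5R^{-4}(R/B)^9Y^{1/2})$. The sum of $Y^{1/2}$ over $|f_2|\le2R/(|e|y)$ is $O(R|e|^{-1}y^{-1/2})$. Summing over $|e|\le B^\eta$ and integrating over $\Theta\le B^\eta$, we obtain
\[
\ll B^{(9/2+5+1)\eta+\ve}\Lambda^{-6}y^{-1/2}\ll B^{-\eta}.
\]
The sum over $R$ is $o(1)$. This completes the proofs of Proposition~\ref{p:error} and Theorem~\ref{t:9}.\qed

\section{Ten variables}\label{s:ten}

\begin{proof}[Proof of Theorem~\ref{t:10}]
We may assume that $n=10$. Suppose that $F$ is anisotropic. Lemma~\ref{l:dim} gives $\dim\Sing X\le5$, and this persists modulo all but finitely many primes. As in Proposition~\ref{p:strata}(1), the restriction of $F$ to any hyperplane modulo such a prime has a singular locus of dimension at most $6$. A cubic form in nine variables which is zero or geometrically reducible has a singular locus of dimension at least $7$. So all these restrictions are absolutely irreducible. By the Lang--Weil estimate and Hensel's lemma, there is a finite set $S_0$ of places such that every hyperplane over $K$ contains a nontrivial zero of $F$ over $K_\sigma$ for all $\sigma\notin S_0$.

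For $\sigma\in S_0$, the form $F$ has a nontrivial zero over $K_\sigma$. At finite places this is the theorem of Lewis \cite{Lew}. As in \S\ref{s:circle}, there is then a smooth zero $x_\sigma$. Choose a hyperplane through $x_\sigma$ other than the tangent hyperplane. By the implicit function theorem, every nearby hyperplane also contains a nontrivial zero over $K_\sigma$. Weak approximation now provides a hyperplane over $K$ on which $F$ has nontrivial zeros everywhere locally. By Theorem~\ref{t:9} it contains a nontrivial zero over $K$, which is a contradiction.
\end{proof}

\end{document}
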